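\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{cor-thm}{Corollary}[theorem]
\newtheorem*{keylemma*}{Key Lemma}
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Robustly empty Fatou sets]{Robustly empty Fatou sets for holomorphic endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $k\geq 3$ there are non-empty open sets of holomorphic endomorphisms of $\PP^k$ whose Fatou set is empty. In particular, maps with an attracting cycle are not dense, contrary to what the Fatou conjecture predicts in dimension one. The proof constructs, near a line, an expanding cone-field of bivectors which is transversal to the kernels of all iterates.
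\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

In what follows, $\PP^k$ is the complex projective space and $\End_d(\PP^k)$ is the space of all its holomorphic self-maps of algebraic degree $d\geq 2$, with the usual topology. The \emph{Fatou set} of such a map is the largest open set on which its iterates form a normal family. It contains every attracting cycle. We say that the Fatou set of $f$ is \emph{robustly empty} if all maps in a neighborhood of $f$ in $\End_d(\PP^k)$ have empty Fatou set.

For $k=1$, the Fatou conjecture on the density of hyperbolicity predicts that every map can be perturbed so as to have an attracting cycle. The problem we address is whether this holds in higher dimension, or whether the Fatou set can be robustly empty. Our first result answers it for all $k\geq 3$.

\begin{theorem}\label{thm-A}
Let $k\geq 3$ and $d=16^m$, with $m$ sufficiently large. There is a non-empty open set $\mathcal U\subset\End_d(\PP^k)$ such that every $g\in\mathcal U$ has empty Fatou set.
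\end{theorem}

\begin{cor-thm}
For these $k$ and $d$, the maps having an attracting cycle are not dense in $\End_d(\PP^k)$.
\end{cor-thm}

We first review earlier work. The classical maps with empty Fatou set are Latt\`es maps and other postcritically finite maps, see \cite{FS92,DS}. Sun and Zhao \cite{SZ} recently proved that a postcritically finite map of $\PP^k$ has empty Fatou set exactly when it has no superattracting cycle. For $k\geq 2$, however, postcritically finite maps are not even Zariski dense \cite{GTV}. In dimension one, Rees \cite{Rees} found sets of positive measure of maps with empty Fatou set. Chaotic attractors in $\PP^k$ were constructed in special families in \cite{FW,JW,Rong}. As for phenomena on open sets of parameters, Dujardin \cite{Duj} obtained robust bifurcations, and Taflin \cite{Taf} obtained attracting sets with robustly non-empty interior. These results do not exclude attracting cycles on an open set, and we are not aware of an earlier example of a robustly empty Fatou set in any dimension. We do not settle the case $k=2$, nor that of small degrees.

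The second result describes the dynamics of the examples. An \emph{attracting set} of $g$ is a set $\bigcap_{i\geq0}g^i(U)$, where $U\neq\emptyset$ is open and $\overline{g(U)}\subset U$.

\begin{theorem}\label{thm-B}
The set $\mathcal U$ can be chosen so that every $g\in\mathcal U$ has the following properties.
\begin{enumerate}
\item The largest Lyapunov exponent of every ergodic invariant probability measure is at least $(\log 2)/k$.
\item The map $g$ has an attracting set different from $\PP^k$, and all its attracting sets are infinite.
\item The map $g$ is uniformly expanding on the support of its measure of maximal entropy, and it is stable in the sense of Berteloot--Bianchi--Dupont \cite{BBD}.
\end{enumerate}
\end{theorem}

The guiding idea comes from the work of Lizana and Ranter \cite{LR} on real surface endomorphisms, extended to higher dimension in \cite{LPPR}. They observed that the obstruction to robust transitivity created by critical points is a \emph{full-dimensional kernel}: the image of the derivative after one critical passage may fall into the kernel at a later one. They showed that the only $C^1$-robust way to prevent this is an invariant cone-field transversal to the kernels, and that such a cone-field constrains the topology. We use this idea constructively, with the following version of their unstable cone-fields.

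Let $K\subset\PP^k$ be compact and $1\leq r\leq k$. Consider a continuous norm $|\cdot|$ and a continuous seminorm $\nu$ on the complex bundle $\Lambda^rT\PP^k$ over a neighborhood of $K\cup f(K)$, such that the cones
$$\mathscr C(z)=\{u\in\Lambda^rT_z\PP^k:\ |u|\leq\nu(u)\}$$
are all different from $\{0\}$. We call $\mathscr C$ an \emph{unstable cone-field of rank $r$ for $f$ over $K$} if, for all $z\in K$ and $0\neq u\in\mathscr C(z)$, the image $u'=\Lambda^rDf_z(u)$ satisfies
\begin{itemize}
\item[(C1)] \emph{Invariance:} $|u'|<\nu(u')$;
\item[(C2)] \emph{Expansion:} $\nu(u')>2\nu(u)$.
\end{itemize}
In particular, $\mathscr C(z)$ is transversal to the kernel of $\Lambda^rDf^i_z$ as long as the orbit of $z$ stays in $K$. A \emph{filtration} for $f$ is a sequence of compact sets $\emptyset=T_0\subset T_1\subset\dots\subset T_k=\PP^k$ with $f(T_j)\subset\inter T_j$. Its \emph{levels} are the compact sets
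$$K_j(f)=T_j\setminus f^{-1}(\inter T_{j-1}),\qquad 1\leq j\leq k.$$

\begin{keylemma*}
Suppose that $f\in\End_d(\PP^k)$ has a filtration and an unstable cone-field over each level. Then the same filtration and cone-fields work for all $g$ near $f$. For such $g$ and every $z\in\PP^k$, there are $i_0\geq0$ and $c>0$ such that
\begin{equation}\label{growth}
\|Dg^i_{g^{i_0}(z)}\|\geq c\,2^{i/k}\qquad\text{for all } i\geq0.
\end{equation}
In particular, the Fatou set of $f$ is robustly empty.
\end{keylemma*}

The proof is short, so we give it at once.

\begin{proof}
The inclusions $g(T_j)\subset\inter T_j$ persist, and $K_j(g)$ lies in any given neighborhood of $K_j(f)$ when $g$ is close to $f$. Conditions (C1) and (C2) are strict inequalities on a compact set of unit vectors. Hence they hold for $g$ over a fixed compact neighborhood of $K_j(f)$.

Given $z$, let $j$ be the least index such that the orbit of $z$ meets $T_j$. From some time $i_0$ on, the orbit stays in $K_j(g)$. For $0\neq u\in\mathscr C(g^{i_0}(z))$ we get $\nu(\Lambda^rDg^i u)\geq2^i\nu(u)$, which gives \eqref{growth}. Thus $g^{i_0}(z)$ is not in the Fatou set. Since $g$ is an open map, its Fatou set is forward invariant, so $z$ is not in it either.
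\end{proof}

Theorems \ref{thm-A} and \ref{thm-B} will follow from the next statement.

\begin{mainthm*}
Let $k\geq3$ and $d=16^m$, with $m$ sufficiently large. There is $f\in\End_d(\PP^k)$ with a filtration such that $T_1$ is a neighborhood of a line, $T_{k-1}\neq\PP^k$, and
\begin{itemize}
\item $f$ has an unstable cone-field of rank two over $K_1(f)=T_1$;
\item $f$ has an unstable cone-field of rank one over $K_j(f)$ for $2\leq j\leq k$, and for $j=k$ the cones are the whole tangent spaces.
\end{itemize}
\end{mainthm*}

The shape of this statement is dictated by topological obstructions in the spirit of \cite{LR}. Let $N$ be $\PP^k$, or a tubular neighborhood of a line with $f(N)\subset N$. Suppose that $E$ is a continuous invariant complex subbundle of $TN$ of corank $r\geq1$, and that $Df$ is invertible on $\mathcal Q=TN/E$. Then $f^*\mathcal Q\simeq\mathcal Q$. Since $f^*$ multiplies $H^{2i}(N)$ by $d^i$, the Chern classes of $\mathcal Q$ vanish.

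For $N=\PP^k$ this gives $c_k(E)=c_k(T\PP^k)\neq0$, which is absurd. This is why we use a filtration. Near a line, it says that $E$ is the kernel of a nowhere vanishing $(r,0)$-form. Such a form cannot be holomorphic, because $\Lambda^rT^*\PP^k$ is a sum of negative bundles on a line. We therefore have to find a holomorphic map that almost preserves the direction of a \emph{non-holomorphic} form.

The other ingredients have the following origins. We start from Desboves' formula for the tangent process on the Fermat cubic, used in dynamics in \cite{BDM}. Correcting approximately holomorphic objects of high degree is an idea familiar from Donaldson's work \cite{Don}, and we do it with a weighted Cauchy formula as in \cite{BA}. Attracting lines obtained by adding small terms to a degenerate map are standard, see \cite{FS01}.

\subsection{Sketch of the proof}
\begin{enumerate}
\item We take a Latt\`es map of degree $d=n^2$ on a line. It has three critical values, and it expands a flat metric by the factor $n$ (Section \ref{sec-prel}).
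\item We thicken it to a model map of rank two. In one normal coordinate we use the cotangent lift, whose Jacobian is constant. In another one we use a H\'enon-like coupling, which takes over at the critical points. A smooth $(2,0)$-form interpolates between the two coordinates (Section \ref{sec-constr}).
\item The model has two smooth, non-holomorphic coefficients that do not depend on $n$. For large $n$ it can be corrected to a polynomial map, with relative error $O(1/n)$. The second exterior power of the derivative is then close to an operator of rank one, which gives the cone-field (Section \ref{sec-tube}).
\item We add terms that are negligible near the line. They make the map an endomorphism, and they give a filtration whose other levels are expanding (Section \ref{sec-outside}).
\end{enumerate}

\section{Preliminaries}\label{sec-prel}

In this section $C$ denotes constants independent of $n$.

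\subsection{A sequence of Latt\`es maps}
Write $x=(a,b)\in\C^2$. From now on, an unqualified \emph{form} is a homogeneous polynomial in $x$. For forms $U,V$ of the same degree $N\geq1$, set $[U,V]=(U_aV_b-U_bV_a)/N$. On the line $a=1$ this equals $UV'-U'V$, where the prime is $d/db$. Put
$$\ell=a+b,\qquad q=a^2-ab+b^2,\qquad \Delta=\ell q=a^3+b^3,\qquad Z=\{\Delta=0\}\subset\PP^1,$$
$$G_1(x)=\bigl(a(a^3+2b^3),\,-b(2a^3+b^3)\bigr),\qquad H_1(x)=a^3-b^3 .$$
For $m\geq1$ let $n=4^m$ and $d=n^2$, and define
$$G=(A,B)=G_1^{2m},\qquad H=\prod_{i=0}^{2m-1}H_1\circ G_1^i .$$
The forms $A,B$ have degree $d$, and $H$ has degree $d-1$.

\begin{lemma}\label{identities}
We have $\Delta\circ G=\Delta H^3$ and $[A,B]=nH^2$. The form $B-bH/n$ vanishes on $Z$. Moreover,
\begin{equation}\label{brackets}
q\,[B,\ell H]=-nA^2+(a-b)BH,\qquad q\,[A,\ell H]=nB^2+(a-b)AH .
\end{equation}
\end{lemma}

\begin{proof}
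Direct computation gives $\Delta\circ G_1=\Delta H_1^3$ and $\det DG_1=-8H_1^2$. The first two identities follow by iteration. If $\Delta(x)=0$, then $G_1(x)=\lambda_1x$ and $H_1(x)=-2\lambda_1$, with $\lambda_1=-a^3$. By induction and homogeneity, $G(x)=\lambda x$ and $H(x)=(-2)^{2m}\lambda=n\lambda$ for some $\lambda$. This proves the third assertion.

On the line $a=1$, differentiating $\Delta H^3=A^3+B^3$ gives
$$\Delta H^2H'=A^2A'+B^2B'-b^2H^3.$$
Using $[A,B]=nH^2$, we obtain
$$\Delta(BH'-B'H)=-nA^2-b^2BH,\qquad \Delta(AH'-A'H)=nB^2-b^2AH.$$
Adding $qBH$ and $qAH$ respectively, and noting that $q-b^2=1-b$, we get \eqref{brackets}.
\end{proof}

On the cubic $\mathcal E=\{a^3+b^3+c^3=0\}$, the map $(x,c)\mapsto(G_1(x),cH_1(x))$ is multiplication by $-2$, when the origin is a flex \cite[\S3]{BDM}. By the Appell--Humbert theorem \cite[\S2]{Mum}, there are a lattice $\Gamma\subset\C$, a number $\kappa>0$ and an entire map $\Theta=(\theta,\theta_2):\C\to(\C^2\times\C)\setminus\{0\}$ which induces an isomorphism of groups $\C/\Gamma\to\mathcal E$ and satisfies
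\begin{equation}\label{autom}
\Theta(w+\gamma)=\alpha(\gamma)\,e^{\kappa(\bar\gamma w+|\gamma|^2/2)}\,\Theta(w),\qquad|\alpha(\gamma)|=1,\quad\gamma\in\Gamma .
\end{equation}
Thus $|\Theta(w)|$ and $|\theta(w)|$ are comparable to $e^{\kappa|w|^2/2}$. The vectors $G_1(\theta(w))$ and $\theta(-2w)$ are proportional, and their ratio is a bounded entire function, hence a constant. After rescaling $\Theta$ we may assume it is $1$, so that $G(\theta(w))=\theta(nw)$.

Let $\|x\|=\lim_i|G_1^i(x)|^{4^{-i}}$ be the exponential of the Green function of $G_1$ \cite{DS}. It is continuous and comparable to $|x|$, and
$$\|sx\|=|s|\,\|x\|,\qquad\|G(x)\|=\|x\|^d,\qquad\|\theta(w)\|=e^{\kappa|w|^2/2}.$$
Put $\Sigma=\{\|x\|=1\}$, so that $G(\Sigma)=\Sigma$.

The map $w\mapsto[\theta(w)]\in\PP^1$ is a Galois covering, ramified exactly over $Z$, whose deck transformations are Euclidean isometries. We denote by $\dist$ the quotient distance on $\PP^1$. Since $\theta_2^3=-\Delta\circ\theta$ and $\theta_2$ has simple zeros, $|\Delta(x)|^{1/3}$ is comparable to $\dist([x],Z)$ on $\Sigma$. We will use the holomorphic discs
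\begin{equation}\label{disc}
x_w(\zeta)=e^{-\kappa\bar w\zeta/n-\kappa|w|^2/2}\,\theta(w+\zeta/n),\qquad|\zeta|\leq1 ,
\end{equation}
which satisfy $\|x_w(\zeta)\|^d=e^{\kappa|\zeta|^2/2}$.

\begin{lemma}\label{bounds}
On $\Sigma$ we have $|A|,|B|\leq C$ and $|H|\leq C\min\{n,|\Delta|^{-1/3}\}$. Moreover, there is $C_0$ independent of $n$ such that the form
$$Q=(a-b)\,A\,\frac Hn\Bigl(B-\frac{bH}{n}\Bigr)$$
satisfies $|Q|\leq C_0|\Delta\circ G|^{1/3}$ on $\Sigma$.
\end{lemma}

\begin{proof}
The first bounds follow from $G(\Sigma)=\Sigma$, from $|H|^3=|\Delta\circ G|/|\Delta|$, and from $\dist([G(x)],Z)\leq n\dist([x],Z)$.

The form $U=B-bH/n$ has degree $d$, is bounded on $\Sigma$ and vanishes on $Z$. The Schwarz lemma, applied to $U\circ x_w$ with $[\theta(w)]\in Z$, gives $|U(x)|\leq Cn\dist([x],Z)$ for $x\in\Sigma$ with $\dist([x],Z)\leq1/n$. For the other $x\in\Sigma$ this bound is trivial. Hence $|Q|\leq C|H||\Delta|^{1/3}=C|\Delta\circ G|^{1/3}$.
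\end{proof}

\subsection{Holomorphic approximation}
A smooth function $\varphi$ on $\C^2\setminus\{0\}$ is \emph{admissible of degree $e\in\mathbb Z$} if $\varphi(sx)=s^e\varphi(x)$ for all $s\in\C^*$, and $\varphi$ is holomorphic over a neighborhood of $Z$. The support of $\bar\partial\varphi$ then projects to a compact set $S_\varphi\subset\PP^1\setminus Z$.

\begin{lemma}\label{approx}
Let $\varphi$ be admissible of degree $e$ and $U\in\{A,H\}$, with $N=\deg U+e\in\{d-1,d\}$. There is a form $\mathcal P(U,\varphi)$ of degree $N$ such that, for $x\in\Sigma$,
$$|\mathcal P(U,\varphi)(x)-U(x)\varphi(x)|\leq\frac{C_\varphi}{n}\exp\Bigl(-\frac{\kappa d}{4}\dist([x],S_\varphi)^2\Bigr),$$
where $C_\varphi$ does not depend on $n$.
\end{lemma}

\begin{proof}
Let $s=(U\varphi)\circ\theta$ and $h=\partial s/\partial\bar w=(U\circ\theta)\,\partial(\varphi\circ\theta)/\partial\bar w$. Both transform under $\Gamma$ by the $N$-th power of the factor in \eqref{autom}. The function $|\partial(\varphi\circ\theta)/\partial\bar w|\,e^{-e\kappa|w|^2/2}$ is periodic and supported over $S_\varphi$. By Lemma \ref{bounds}, $U$ is bounded independently of $n$ on the part of $\Sigma$ lying over $S_\varphi$. Hence $|h(w)|\leq C_\varphi e^{N\kappa|w|^2/2}$. Define
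$$s_1(w)=\frac1\pi\int_\C\frac{e^{N\kappa\bar v(w-v)}}{w-v}\,h(v)\,d\mathrm{Leb}(v).$$
We have
$$|e^{N\kappa\bar v(w-v)}|\,e^{N\kappa|v|^2/2}=e^{N\kappa|w|^2/2}\,e^{-N\kappa|w-v|^2/2}.$$
So the integral converges, and with $\rho=\dist([\theta(w)],S_\varphi)$,
$$|s_1(w)|\,e^{-N\kappa|w|^2/2}\leq 2C_\varphi\int_\rho^\infty e^{-N\kappa t^2/2}\,dt\leq\frac{C'_\varphi}{n}\,e^{-\kappa d\rho^2/4}.$$
The numerator of the kernel is holomorphic in $w$ and equals $1$ at $w=v$. Therefore $\partial s_1/\partial\bar w=h$. The substitution $v\mapsto v+\gamma$ shows that $s_1$ transforms under $\Gamma$ as $s$ does.

It follows that $t\Theta(w)\mapsto t^N(s-s_1)(w)$ is a well-defined holomorphic function on the punctured cone over $\mathcal E$. Average it over the three points $(x,c)$ lying above $x$. The result is continuous on $\C^2\setminus\{0\}$, holomorphic where $\Delta\neq0$, and homogeneous of degree $N$. So it is a form. The estimate survives the averaging, because $U\varphi$ and the bound depend only on $x$.
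\end{proof}

\section{Construction of the endomorphism}\label{sec-constr}

Fix $k\geq3$. We write $z=(z_0,\dots,z_k)=(x,y)$, where $x=(a,b)=(z_0,z_1)$ and $y=(z_2,\dots,z_k)$, and $|y|$ is the maximum norm. There are three parameters, chosen in this order: $\eta>0$ is small, $\eps>0$ is small with respect to $\eta$, and $n$ is large with respect to both. Constants $C$ and $O(\cdot)$ depend only on $k$. A subscript $\eta$ allows dependence on $\eta$, and a subscript $\eps$ allows dependence on $\eta$ and $\eps$. No constant depends on $n$.

\subsection{The transversal form}
Since $a\neq0$ on $Z$, we can fix once and for all a smooth function $\beta:\PP^1\to[0,1]$ which equals $1$ near $Z$ and is supported in the open set
$$\{[x]:\ x\in\Sigma,\ 2C_0|\Delta(x)|^{1/3}<|a|^3\}.$$
The functions $\xi_2=\beta/a^3$ and $\xi_3=(1-\beta)/\Delta$ are admissible of degree $-3$, and $\xi_2a^3+\xi_3\Delta=1$. For $x\neq0$ set
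$$\xi_x(y)=\xi_2(x)z_2+\xi_3(x)z_3,\qquad\Omega_z=dz_0\wedge dz_1\wedge\bigl(\xi_2(x)\,dz_2+\xi_3(x)\,dz_3\bigr).$$
Lemma \ref{bounds} and the choice of $\beta$ give, on $\Sigma$,
\begin{equation}\label{transv}
\bigl|(\xi_2\circ G)\,(A^3-Q)+(\xi_3\circ G)\,(\Delta\circ G)\bigr|=\bigl|1-(\xi_2\circ G)\,Q\bigr|\geq\frac12 .
\end{equation}
This inequality will keep the image of one step away from the kernel of the next.

\subsection{The model maps}
Choose a smooth function $\mu:\PP^1\to(0,\infty)$, depending on $\eps$ but not on $n$, such that
\begin{itemize}
\item $\mu$ is locally constant near $Z$, and $\mu=\eps^2$ near the two zeros of $q$;
\item $\mu([x])\geq|q(x)|$ for $x\in\Sigma$.
\end{itemize}
For instance, interpolate between $\eps^2$ and a large constant inside the region where $|q|<\eps^2$. Put
$$\delta=\frac{16}{\eps n},\qquad p=(a-b)b.$$
For a number $r>0$, define $\Phi^r:\C^2\times\C\to\C^{k+1}$ by $\Phi^r(x,t)=\Phi_0(x)+t\,\Phi_1(x)$, where
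$$\Phi_0=(A,B,Y,0,0,\dots,0),\qquad\Phi_1=(\sigma_0,0,\sigma_2,\sigma_3,0,\dots,0),$$
$$Y=\delta r\ell H,\qquad\sigma_0=-\frac{\eps qA}{r},\qquad\sigma_2=\frac{\eps\delta pA}{n^2},\qquad\sigma_3=\eps\delta\Delta H .$$
The $\sigma_i$ have degree $d+2$. Thus $\Phi^r$ is homogeneous of degree $d$ when $t$ is given weight $-2$. Let
$$W^r=\frac1d\,\partial_a\Phi^r\wedge\partial_b\Phi^r\wedge\partial_t\Phi^r\in\Lambda^3\C^{k+1},$$
and denote its coordinates by $W_{ijl}$. For $z=(x,y)$ with $x\neq0$, write $W(z)=W^{\mu(x)}(x,\xi_x(y))$.

\begin{lemma}\label{model}
If $n$ is large, $x\in\Sigma$ and $|y|\leq1$, then $|W(z)|\leq C_\eps$ and
$$W_{012}(z)=16(A^3-Q)+O(\eps),\qquad W_{013}(z)=16\,\Delta\circ G+O(\eps).$$
\end{lemma}

\begin{proof}
On $a=1$, Euler's identity gives
$$W^r=\Phi^r\wedge(\Phi^r)'\wedge\Phi_1=\Phi_0\wedge\Phi_0'\wedge\Phi_1+t\,\Phi_0\wedge\Phi_1'\wedge\Phi_1 .$$
The only coordinates that can be non-zero are therefore
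\begin{align*}
W_{012}&=\sigma_0[B,Y]+\sigma_2[A,B]+tB[\sigma_0,\sigma_2],\\
W_{013}&=\sigma_3[A,B]+tB[\sigma_0,\sigma_3],\\
W_{023}&=\sigma_3[A,Y]+t\bigl(Y[\sigma_0,\sigma_3]-A[\sigma_2,\sigma_3]\bigr),\\
W_{123}&=\sigma_3[B,Y]-tB[\sigma_2,\sigma_3].
\end{align*}
By homogeneity these formulas hold for all $(x,t)$. Lemma \ref{identities} and $\eps\delta n=16$ give the exact identities
$$\sigma_0[B,Y]+\sigma_2[A,B]=\eps\delta\Bigl(nA^3-(a-b)ABH+\frac{pAH^2}{n}\Bigr)=16(A^3-Q),$$
$$\sigma_3[A,B]=\eps\delta n\,\Delta H^3=16\,\Delta\circ G .$$

Now take $x\in\Sigma$, $r=\mu(x)$ and $t=\xi_x(y)$. Then $|t|\leq C$, $|q|\leq r$ and $C_\eps^{-1}\leq r\leq C_\eps$. By \eqref{brackets} and Lemma \ref{bounds}, both $q[A,\ell H]$ and $q[B,\ell H]$ are $O(n)$. Hence
\begin{align*}
[\sigma_0,\sigma_3]&=-\eps^2\delta\,\frac qr\cdot q[A,\ell H]=O(\eps),\\
[\sigma_0,\sigma_2]&=-\frac{\eps^2\delta}{rn^2}A^2[q,p]=O_\eps(n^{-3}),\\
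[\sigma_2,\sigma_3]&=\frac{\eps^2\delta^2}{n^2}\bigl(pq[A,\ell H]+A\ell H[p,q]\bigr)=O_\eps(n^{-3}).
\end{align*}
Finally, $Y=O_\eps(1)$ and $\sigma_3[U,Y]=\eps\delta^2r\,\ell H\cdot q[U,\ell H]=O_\eps(1)$ for $U=A,B$. The lemma follows.
\end{proof}

\subsection{The endomorphism and its filtration}
Consider the smooth map $\Phi^\flat(x,y)=\Phi^{\mu(x)}(x,\xi_x(y))$. Its first four coordinates are
$$A-\eps\sum_iA\cdot\frac{q\xi_i}{\mu}\,z_i,\qquad B,\qquad\delta H\cdot(\mu\ell)+\frac{\eps\delta}{n^2}\sum_iA\cdot(p\xi_i)\,z_i,\qquad\eps\delta\sum_iH\cdot(\Delta\xi_i)\,z_i,$$
where $i\in\{2,3\}$, and the others vanish. The functions $q\xi_i/\mu$, $\mu\ell$, $p\xi_i$ and $\Delta\xi_i$ are admissible and independent of $n$. Replace each product $U\cdot\varphi$ marked with a dot by the form $\mathcal P(U,\varphi)$ of Lemma \ref{approx}. This gives a homogeneous polynomial map of degree $d$, affine in $y$, which we write as $(G(x),0)+\Pi(z)$.

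For $1\leq j\leq k$ put
$$\|z\|_j=\max\{\|x\|,|z_2|/2,\dots,|z_j|/2\},$$
so that $\|z\|_1=\|x\|$. We claim that, for $n$ large,
\begin{equation}\label{small}
|\Pi(z)|\leq C\eps\,\|z\|_k^d .
\end{equation}
As $\Pi$ is affine in $y$, it suffices to bound its coefficients by $C\eps$ on $\Sigma$. We have $|\eps Aq\xi_i/\mu|\leq C\eps$. Near the zeros of $q$ we have $\mu=\eps^2$, so $|\delta H\mu\ell|\leq C\delta n\eps^2=O(\eps)$. Away from them, $|\ell H|\leq C|\ell|^{2/3}|q|^{-1/3}\leq C_\eps$, so this term is $O_\eps(1/n)$. The remaining terms, and the errors in Lemma \ref{approx}, are $O_\eps(1/n)$. This proves \eqref{small}.

Define $\Psi(z)=\bigl(G(x),(z_2/2)^d,\dots,(z_k/2)^d\bigr)$ and the invertible triangular linear map
$$M(X)=\bigl(X_0-X_2,\ X_1,\ \eta(X_2-X_3),\ \dots,\ \eta^{k-2}(X_{k-1}-X_k),\ \eta^{k-1}X_k\bigr).$$
It preserves the subspace $\C^{j+1}$ of the first $j+1$ coordinates, for $1\leq j\leq k$. We call $M_j$ its restriction to that subspace; note that $M_1$ is the identity. Our map and filtration are
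$$F=M\circ\Psi+\Pi,\qquad T_j=\{[z]:\ |z_i|\leq\|z\|_j\ \text{ for all } i>j\}.$$
The sets $T_j$ are compact and increasing. Moreover, $T_1$ is a neighborhood of the line $y=0$, $T_{k-1}\neq\PP^k$ and $T_k=\PP^k$.

\begin{lemma}\label{trap}
The map $F$ induces $f\in\End_d(\PP^k)$, and $f(T_j)\subset\inter T_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $[z]\in T_j$ with $\|z\|_j=1$, and put $X=\Psi(z)$. Then $\|z\|_k=1$, $|X_i|\leq2^{-d}$ for $i>j$, and
\begin{equation}\label{maxone}
\max\{\|(X_0,X_1)\|,|X_2|,\dots,|X_j|\}=1 .
\end{equation}
By \eqref{small},
\begin{equation}\label{Fform}
F(z)=\bigl(M_j(X_0,\dots,X_j),0\bigr)+O(\eps).
\end{equation}
So $\|F(z)\|_j\geq C_\eta^{-1}$, while $F_i(z)=O(\eps)$ for $i>j$. The case $j=k$ shows that $F$ vanishes only at the origin, and the other cases give the inclusions.
\end{proof}

\section{Proof of Main Theorem}

It remains to find the cone-fields. We treat $T_1$ first, and then the other levels.

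\subsection{The cone-field near the line}\label{sec-tube}
For $z\neq0$, identify $\Lambda^2T_{[z]}\PP^k$ with $z\wedge\Lambda^2\C^{k+1}$ by sending the class $u$ of $v\wedge v'$ to $\tau=z\wedge v\wedge v'$. The Fubini--Study norm is $|u|=|\tau|/|z|^3$. Since the $\xi_i$ have degree $-3$, the formula $\omega(u)=\Omega_z(\tau)$ defines a smooth nowhere vanishing $(2,0)$-form $\omega$ on $\{x\neq0\}\subset\PP^k$. By Euler's identity, $\Lambda^2Df$ is represented by
$$L_z=\frac1d\Lambda^3DF_z:\quad z\wedge v\wedge v'\longmapsto F(z)\wedge DF_zv\wedge DF_zv'.$$
The next lemma says that this operator is almost of rank one.

\begin{lemma}\label{rankone}
If $n$ is large, $z=(x_*,y)$ with $x_*\in\Sigma$ and $|y|\leq1$, and $\tau\in z\wedge\Lambda^2\C^{k+1}$, then
$$|L_z\tau-\Omega_z(\tau)\,W(z)|\leq C_\eps|\tau|/n .$$
\end{lemma}

\begin{proof}
Freeze the coefficients at $x_*$. That is, set $r=\mu(x_*)$, $\beta_*=\beta(x_*)$ and
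$$\xi^*_x(y)=\frac{\beta_*z_2}{a^3}+\frac{(1-\beta_*)z_3}{\Delta(x)},\qquad\Phi^*(x,y)=\Phi^r\bigl(x,\xi_x^*(y)\bigr),$$
omitting any term of $\xi^*$ whose coefficient is zero. The map $\Phi^*$ is homogeneous of degree $d$. It is holomorphic over a neighborhood of $[x_*]$ of uniform size, because $\beta=0$ near $a=0$ and $\beta=1$ near $Z$.

The map $(x,y)\mapsto(x,\xi^*_x(y))$ pulls $da\wedge db\wedge dt$ back to a $3$-form which equals $\Omega_z$ at $z$. By the chain rule,
$$L^*_z\tau:=\frac1d\Lambda^3D\Phi^*_z(\tau)=\Omega_z(\tau)\,W(z).$$
So we have to compare $L_z$ with $L_z^*$. Note that for $|y|\leq3/2$ the map $F$ differs from $(G(x),0)+\Pi$ by $O((3/4)^d)$. Fix a compact neighborhood $Z'$ of $Z$ inside an open set on which $\beta=1$ and $\mu$ is locally constant.

\smallskip
\emph{Case I: $[x_*]\in Z'$.} On a ball about $z$ of radius independent of $n$ and $z$, we have $\Phi^*=\Phi^\flat$, and $[x]$ stays at a definite distance from all the sets $S_\varphi$. By Lemmas \ref{bounds} and \ref{approx}, there is $c>0$ independent of $n$ such that, on this ball,
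$$|F-\Phi^*|\leq C_\eps e^{-cd}\max\{1,\|x\|\}^d,\qquad|\Phi^*|\leq C_\eps\max\{1,\|x\|\}^d.$$
Shrink the radius, independently of $n$ and $z$, so that $\|x\|\leq e^{c/10}$ on the ball. Cauchy's inequalities give
$$|DF_z-D\Phi^*_z|\leq C_\eps e^{-9cd/10},\qquad|D\Phi_z^*|\leq C_\eps e^{cd/10}.$$
Hence $\|L_z-L_z^*\|\leq C_\eps e^{-7cd/10}$.

\smallskip
\emph{Case II: $[x_*]\notin Z'$.} After multiplying $z$ by a number of modulus one, we have $x_*=x_w(0)$, where $x_w$ is the disc \eqref{disc} and $w$ lies in a fixed compact fundamental domain of $\Gamma$. Then $x_w(\zeta)=x_*+O(1/n)$, and $\|x_w(\zeta)\|^d$ is bounded above and below. The disc stays at a definite distance from $Z$, so $A$, $B$ and $H$ are $O_\eps(1)$ on it. For $|\zeta|\leq1$ and $|y|\leq3/2$, consider the holomorphic maps
$$P(\zeta,y)=F(x_w(\zeta),y),\qquad P^*(\zeta,y)=\Phi^*(x_w(\zeta),y).$$
Their coordinates satisfy
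\begin{equation}\label{sizes}
\begin{aligned}
P_i^*&=O_\eps(1),&P_i-P_i^*&=O_\eps(n^{-1})&&\text{for } i=0,1,\\
P_i^*&=O_\eps(n^{-1}),&P_i-P_i^*&=O_\eps(n^{-2})&&\text{for } i\geq2 .
\end{aligned}
\end{equation}
Indeed, the coordinates of index $i\geq2$ carry the factor $\delta=O_\eps(1/n)$. Replacing a product $U\cdot\varphi$ by $\mathcal P(U,\varphi)$ changes it by $O_\eps(1/n)$. So does freezing, because $\varphi$ and its frozen version agree at $x_*$ and are uniformly Lipschitz near that point.

By Cauchy's inequalities, the bounds \eqref{sizes} also hold for the first derivatives at $\zeta=0$, $|y|\leq1$. Every $3\times3$ minor involves at least one coordinate of index $i\geq2$. Therefore, for any two derivations $\partial,\partial'$ among $\partial_\zeta,\partial_{z_2},\dots,\partial_{z_k}$,
\begin{equation}\label{minors}
P\wedge\partial P\wedge\partial'P-P^*\wedge\partial P^*\wedge\partial'P^*=O_\eps(n^{-2}).
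\end{equation}

The vector $v=n\,x_w'(0)$ is bounded and does not depend on $n$. Moreover $|x_*\wedge v|\geq C_\eps^{-1}$, since $[\theta]$ is unramified away from $Z$. Let $e_i$ be the coordinate vectors of $\C^{k+1}$. The trivectors $z\wedge(v,0)\wedge e_i$ and $z\wedge e_i\wedge e_l$, with $i,l\geq2$ and $i<l$, form a basis of $z\wedge\Lambda^2\C^{k+1}$ whose dual basis is bounded by $C_\eps$. The operator $L_z$ sends them to $nP\wedge\partial_\zeta P\wedge\partial_{z_i}P$ and $P\wedge\partial_{z_i}P\wedge\partial_{z_l}P$. The same holds for $L^*_z$ and $P^*$. So \eqref{minors} gives the lemma.
\end{proof}

\begin{prop}\label{cone-tube}
The map $f$ has an unstable cone-field of rank two over $T_1$.
\end{prop}

\begin{proof}
Represent a point of $T_1$ by $z=(x,y)$ with $x\in\Sigma$ and $|y|\leq1$. By \eqref{Fform}, $F(z)=(G(x),0)+O(\eps)$. The functions $\xi_i$ are Lipschitz near $\Sigma$, with a constant independent of all parameters. Hence Lemma \ref{model} and \eqref{transv} give
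$$|\Omega_{F(z)}(W(z))|=\bigl|(\xi_2\circ G)\,W_{012}+(\xi_3\circ G)\,W_{013}\bigr|+O(\eps)\geq8-O(\eps)\geq6 .$$
By Lemmas \ref{model} and \ref{rankone}, there is $C_1$, depending on $\eps$ but not on $n$, such that every bivector $u$ at a point of $T_1$ and its image $u'=\Lambda^2Df(u)$ satisfy
$$|u'|\leq C_1|\omega(u)|+\frac{C_1}{n}|u|,\qquad|\omega(u')|\geq6|\omega(u)|-\frac{C_1}n|u| .$$
Take $\nu=R\,|\omega|$, where $R\geq C_1+1$ is independent of $n$ and so large that the cones $\{|u|\leq\nu(u)\}$ are non-trivial near $T_1$. If $n\geq C_1R$ and $u\neq0$ is in the cone, then
$$|\omega(u')|\geq5|\omega(u)|>0,\qquad|u'|\leq(C_1+1)|\omega(u)|<R\,|\omega(u')| .$$
These are (C2) and (C1).
\end{proof}

\subsection{The cone-fields on the other levels}\label{sec-outside}
Fix $2\leq j\leq k$. In the affine chart $z_j=2$ we write $z=(h,2,v)$, with $h\in\C^j$ and $v\in\C^{k-j}$. Let
$$\psi(h)=\bigl(G(z_0,z_1),(z_2/2)^d,\dots,(z_{j-1}/2)^d\bigr),\qquad\zeta^*=(1,0,1,\dots,1)\in\C^j .$$
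Fix $\rho>0$, depending only on $k$, such that $\Delta(\zeta_0,\zeta_1)\,\zeta_2\cdots\zeta_{j-1}\neq0$ on the closure of the ball $\mathbb B=\{|\zeta-\zeta^*|<2\rho\}$. By Lemma \ref{identities}, the critical values of $G$ lie in $\{\Delta=0\}$. Hence the proper map $\psi$ is unramified over $\mathbb B$, and $\psi^{-1}(\mathbb B)$ is the union of the images of inverse branches $\chi:\mathbb B\to\C^j$.

\begin{lemma}\label{branches}
As $n\to\infty$, the derivatives $D\chi$ tend to zero on $\{|\zeta-\zeta^*|\leq\rho\}$, uniformly over all branches.
\end{lemma}

\begin{proof}
The branches are uniformly bounded, so it suffices to show that any limit of branches with $n\to\infty$ is constant. Its coordinates of index at least $2$ have constant modulus $2$, so they are constant. Its first two coordinates define a holomorphic map into $\Sigma$. The projection of this map to $\PP^1$ is constant, because $G$ is covered by $w\mapsto nw$, so that the branches project to sets of diameter $O(1/n)$. Thus the map has the form $s(\zeta)x_0$ with $|s|\equiv1$, and it is constant.
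\end{proof}

\begin{prop}\label{cone-out}
The sets $K_j(f)$ and $f(K_j(f))$ lie in the chart $z_j=2$, and $\{(\dot h,\dot v):|\dot v|\leq|\dot h|\}$ is an unstable cone-field of rank one over $K_j(f)$.
\end{prop}

\begin{proof}
Let $[z]\in K_j(f)$ with $\|z\|_j=1$, and put $X=\Psi(z)$. We may assume $\eps\leq\eta^k$. By \eqref{Fform}, $F_i(z)=O(\eta^{j-1})$ for all $i\geq j$. Since $f([z])\notin\inter T_{j-1}$, one of these coordinates has modulus at least $\|F(z)\|_{j-1}$. So $F_i(z)=O(\eta^{j-1})$ for $i<j$ as well. Using \eqref{Fform} again,
$$X_0-X_2=O(\eta),\qquad X_1=O(\eta),\qquad X_i-X_{i+1}=O(\eta)\quad(2\leq i<j).$$
Together with \eqref{maxone}, this gives $|X_j|\geq C^{-1}$ and $(X_0,\dots,X_{j-1})/X_j=\zeta^*+O(\eta)$. We fix $\eta$ so small that the last error is less than $\rho$.

Rescale $z$ so that $z_j=2$. The factor has modulus $|X_j|^{-1/d}=1+O(1/d)$. We obtain $z=(\chi(\zeta),2,v)$ for some branch $\chi$, with $|\zeta-\zeta^*|<\rho$ and $\max_i|v_i|\leq5/4$.

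On the larger domain where $\zeta\in\mathbb B$ and $\max_i|v_i|<3/2$, the point $z=(\chi(\zeta),2,v)$ satisfies $\|z\|_k^d\leq C$. By \eqref{small},
$$F(z)=\bigl(M_j(\zeta,1),0\bigr)+O(\eps)=\bigl(M_{j-1}(\zeta-\zeta^*),\ \eta^{j-1},\ 0\bigr)+O(\eps).$$
Thus the image lies in the chart, where it has coordinates
$$(h',v')=\bigl(2\eta^{1-j}M_{j-1}(\zeta-\zeta^*),\,0\bigr)+O_\eta(\eps).$$
The error is holomorphic in $(\zeta,v)$. So its derivative is $O_\eta(\eps)$ at the points coming from $K_j(f)$.

Let $(\dot h,\dot v)\neq0$ be a tangent vector at such a point, with $|\dot v|\leq|\dot h|$, and put $\dot\zeta=D\psi(\dot h)$. By Lemma \ref{branches}, $|\dot\zeta|\geq R_n|\dot h|$ with $R_n\to\infty$. In particular $|\dot v|\leq|\dot\zeta|$. For $\eps$ small with respect to $\eta$, the image vector satisfies
$$|\dot h'|\geq C_\eta^{-1}|\dot\zeta|,\qquad|\dot v'|\leq C_\eta\eps|\dot\zeta|\leq\tfrac12|\dot h'| .$$
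For $n$ large we get $|\dot h'|\geq3|\dot h|$. So (C1) and (C2) hold for the Euclidean norm and $\nu=\sqrt2\,|\dot h|$.
\end{proof}

For $j=k$ there is no variable $v$, and the cone is the whole tangent space. Lemma \ref{trap} and Propositions \ref{cone-tube} and \ref{cone-out} therefore prove the Main Theorem. \qed

\section{Consequences of Main Theorem}

\subsection{Proof of Theorem \ref{thm-A}}
Let $f$ be given by the Main Theorem. Let $\mathcal U$ be the neighborhood of $f$ given by the Key Lemma. Every $g\in\mathcal U$ has empty Fatou set, and in particular has no attracting cycle. \qed

\subsection{Proof of Theorem \ref{thm-B}}
Let $g\in\mathcal U$. For an ergodic measure, $\frac1i\log\|Dg^i_z\|$ converges to the largest Lyapunov exponent on a forward invariant set of full measure. So (1) follows from \eqref{growth}.

The region $\inter T_1$ defines an attracting set different from $\PP^k$. Suppose that some attracting set $\bigcap_ig^i(U)$ is finite. Then the sets $g^i(U)$ eventually lie in a bounded part of an affine chart. By Montel's theorem $U$ is contained in the Fatou set, a contradiction. This proves (2).

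For (3) we use two standard facts \cite{DS}: the measure of maximal entropy is the limit of the equidistributed measures on the $i$-th preimages of almost any point, and its support $J^*$ is totally invariant. Take such a point outside $T_{k-1}$. All its preimages are outside $T_{k-1}$, so $J^*$ does not meet $\inter T_{k-1}$. By invariance, $J^*\subset K_k(g)$, where $Dg$ expands every vector by a factor of at least $2$ in the norm of the chart.

In particular $J^*$ contains no critical point. By total invariance, it does not meet the postcritical set. By \cite[Theorem 1.6]{BBD}, the bifurcation locus is the closure of the set of Misiurewicz parameters, and at such a parameter a repelling periodic point of $J^*$ belongs to the postcritical set. There is no such parameter in the open set $\mathcal U$, so every $g\in\mathcal U$ is stable. \qed

\end{document}
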